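\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{parskip}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\Fq}{\mathbb F_q}
\newcommand{\PP}{\mathbb P}
\newcommand{\bQ}{\overline{\mathbb Q}}
\newcommand{\bQl}{\overline{\mathbb Q}_l}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\spin}{\mathrm{spin}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\disc}{\operatorname{disc}}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
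\newcommand{\ov}{\overline}

\begin{document}

\title[Motivic Spin representations for all $m\ge5$]{Motivic Galois representations of $\Q$ with monodromy $\Spin_m$ for all $m\ge 5$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $m\ge5$ we construct a strictly compatible system of representations $\Gamma_\Q\to\Spin_m(\bQl)\to\GL_N(\bQl)$ that occurs in the cohomology of a smooth projective variety and has monodromy group $\Spin_m$ for a density one set of primes $l$. Such systems were known for $m\equiv0,1,7 \bmod 8$ by work of S.~Tang. Under the Hodge and Tate conjectures, the range $m\ge5$ is the largest possible. For $m\ge6$ the coefficient field is $\Q$, and the construction rests on Waldspurger's formula over function fields. For $m=5$ we give an isolated example.
\end{abstract}

\maketitle

\section{Introduction}

A question of Serre \cite[\S8]{Se94} is to determine the reductive groups that arise from motives over $\Q$. We consider its $l$-adic form, which asks for the monodromy groups of representations of $\Gamma_\Q$ on pieces of \'etale cohomology. Orthogonal groups are easy to find there. To pass to a spin group one has to overcome two difficulties: there is an obstruction in the Brauer group to lifting the Galois representation, and a lift, when it exists, does not come with a variety.

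The Kuga--Satake construction, its generalizations by Patrikis \cite{Pa}, and the work of Kret and Shin \cite{KS} produce motivic representations valued in $\mathrm{GSpin}_m$. For the semisimple group $\Spin_m$, Tang \cite[Theorem 1.1]{Ta} constructed motivic compatible systems when $m\ge7$ and $m\equiv0,1,7\bmod 8$. His method is potential automorphy, and the congruence is what makes it applicable. We remove the congruence.

Put $N=2^{\lfloor m/2\rfloor}$ and let $\spin:\Spin_m\to\GL_N$ be the spin representation. For even $m$ this means the sum of the two half-spin representations, so $\spin$ is always faithful.

\begin{thm}[Theorems \ref{thm:six} and \ref{thm:five}, Proposition \ref{prop:coh}]\label{main}
Let $m\ge5$. There are a number field $M$ and a strictly compatible system
\[R_\lambda:\Gamma_\Q\to\GL_N(\ov M_\lambda)\]
with coefficients in $M$ that has the following properties.
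\begin{enumerate}
\item For every $\lambda$ we have $R_\lambda=\spin\circ r_\lambda$ for a homomorphism $r_\lambda:\Gamma_\Q\to\Spin_m(\ov M_\lambda)$.
\item There is a density one set $\mc L$ of rational primes such that $r_\lambda$ has Zariski-dense image whenever $\lambda$ lies above $\mc L$.
\item There are a smooth projective variety $X/\Q$ and an integer $i$ such that every $R_\lambda$ is a subrepresentation of $H^{2i}(X_{\bQ},\ov M_\lambda(i))$.
\end{enumerate}
If $m\ge6$, one can take $M=\Q$, and $\mc L$ can be made to contain any given finite set of primes. If $8\mid m$, each half-spin summand forms a strictly compatible system by itself. If $m=5$, one can take $M=\Q(\zeta_8)$ and $\mc L=\{l\ne5\}$.
\end{thm}

The groups left out are $\Spin_3=\mathrm{SL}_2$ and $\Spin_4=\mathrm{SL}_2\times\mathrm{SL}_2$. The Hodge and Tate conjectures imply that they do not occur. The theorem does not assert that the Hodge--Tate weights are distinct, and for $m\equiv3,4,5\bmod8$ the same conjectures forbid it. We also do not prove potential automorphy. These points are discussed in \S\ref{sec:comp}.

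\textbf{Methods and organization of this paper.}
Let $m\ge6$. In \S\ref{sec:orth} we construct a family of $m$-dimensional orthogonal representations $V$ in the cohomology of quadratic twists of a rational elliptic surface. The monodromy of such families was studied by Katz \cite{Ka2} and Hall \cite{Ha}, and Zywina \cite{Zy} controlled their spinor norms through central $L$-values.

The square of the spin character is essentially $\det(1+g\mid V)$. At a Frobenius element this is a central $L$-value over a function field, so Waldspurger's formula provides a square root, namely a toric period. The idea that toric periods geometrize to half-spin representations is due to Lysenko \cite[\S1]{Ly}. He works with unramified local systems in characteristic $p$ and suggests that the outcome could be motivic. We need only the classical formula. In \S\ref{sec:period} we show that the periods for varying $p$ are the point counts of fixed varieties in characteristic zero. In \S\ref{sec:lift} a character-theoretic argument turns this into a lift of $V$ to $\Spin_m$, which resolves both of the difficulties above. In \S\ref{sec:comps} we specialize to $\Q$ and study the monodromy with the methods of Larsen and Pink \cite{LP}.

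The case $m=5$ is treated in \S\ref{sec:five} by a different construction, in the spirit of Scholl's representations attached to noncongruence forms of weight three \cite{Sc}. Part (3) is proved in \S\ref{sec:coh}.

\subsection{Notation}
We write $\Gamma_K$ for the absolute Galois group of a field $K$ and $\Fr$ for a geometric Frobenius element. The monodromy group of a representation is the Zariski closure of its image. Varieties need not be connected. Let $\chi$ be the character of $\spin$, and let $\varepsilon\in\{0,1\}$ be congruent to $m$ modulo $2$. If $V$ is the standard representation, comparison of weights gives
\begin{equation}\label{eq:spin}
\det(1+g\mid V)=2^{\varepsilon}\chi(g)^2\qquad(g\in\Spin_m).
\end{equation}

Let $E$ be a non-isotrivial elliptic curve over $K(t)$, where $K$ has characteristic $0$ or greater than $3$. Let $\mf n$ be its conductor and $V_lE$ its rational Tate module. Put
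\[V(E)=H^1(\PP^1_{\ov K},\iota_*V_lE),\]
where $\iota$ denotes the inclusion of the generic point of a curve. This is an orthogonal representation of $\Gamma_K$ of weight $0$ and dimension $\deg\mf n-4$. It is the orthogonal complement of the zero section and the fibre components in $H^2(1)$ of the elliptic surface. For $K=\Fq$ we have $L(E,T)=\det(1-qT\,\Fr\mid V(E))$.

Strict compatibility is meant as in \cite[\S5.1]{BLGGT}. The $R_\lambda$ are semisimple and de Rham, crystalline outside a fixed finite set of primes, with Hodge--Tate weights independent of $\lambda$. For every $p$, the Frobenius-semisimple Weil--Deligne representation at $p$ is independent of $\lambda\nmid p$, and it is unramified for almost all $p$.

We use two facts about a smooth projective variety over $\Q_p$ and primes $l\ne p$.
\begin{itemize}
\item[(S)] The alternating trace on cohomology of an element of the Weil group, composed with an algebraic correspondence, is rational and independent of $l$ \cite[Theorem 0.1]{Sa}.
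\item[(RZ)] For a surface, the Weil--Deligne representation on $H^2$ is pure of weight $2$ (\cite{RZ}, combined with alterations).
\end{itemize}

\begin{lem}\label{lem:strict}
Let $Z/\Q$ be smooth and projective and let $w\in\Z$. For each $\lambda$ let $S_\lambda$ be a representation of $\Gamma_\Q$ whose Jordan--H\"older factors occur in $H^*(Z_{\bQ},\ov M_\lambda(w))$, with Hodge--Tate weights independent of $\lambda$. Suppose that for every $p$ and $\lambda\nmid p$, the Weil--Deligne representation of $S_\lambda$ at $p$ is pure of weight $0$, with traces in $M$ that are independent of $\lambda$. Then the semisimplifications of the $S_\lambda$ are strictly compatible.
\end{lem}
\begin{proof}
The conditions at $l$ follow from the comparison theorems. The determinant of a Jordan--H\"older factor of $S_\lambda$ is a de Rham character of $\Gamma_\Q$ of weight $0$, so it has finite order. By \cite[Lemma 1.4]{TY}, a filtration of a pure Frobenius-semisimple Weil--Deligne representation of weight $0$ splits if the determinants of its graded pieces have weight $0$. Hence semisimplifying $S_\lambda$ does not change its Frobenius-semisimple Weil--Deligne representation. By the same lemma, a pure Frobenius-semisimple representation is determined by its traces.
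\end{proof}

\section{Construction of orthogonal Galois representations}\label{sec:orth}

Let $E/K(t)$ be non-isotrivial and let $f$ be a squarefree binary form over $K$ of degree $2k>0$. Let $\varphi:Y\to\PP^1$ be the double cover $y^2=f$, and let $E_f$ be the corresponding twist of $E$. We call $(E,f)$ a \emph{Heegner pair of type $(k,j)$} if $Y(K)\neq\emptyset$ and the following hold.
\begin{itemize}
\item Exactly $j$ bad places of $E$ ramify in $Y$. They have degree one, and $E$ has split multiplicative reduction at them.
\item All other bad places of $E$ split in $Y$.
\end{itemize}
For such a pair put $U=V(E)\oplus V(E_f)$.

\begin{lem}\label{lem:det}
We have $\dim V(E_f)=\dim V(E)+4k-j$. If $K$ is finitely generated, then $\det U=1$.
\end{lem}
\begin{proof}
The curve $E_f$ has conductor exponent $2$ at every zero of $f$, which gives the dimension. For the determinant, Chebotarev's theorem reduces us to finite $K$. Then $\det(-\Fr\mid U)$ is the root number of $E$ over $K(Y)$. The two places above a split place contribute equal signs, and each of the $j$ ramified bad places contributes $-1$. So the root number is $(-1)^j=(-1)^{\dim U}$.
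\end{proof}

From now until the end of \S\ref{sec:comps} we assume $m\ge6$, and we write
\[m=4k+\nu-j,\qquad k\ge2\text{ even},\qquad(\nu,j)\in\{(0,2),(0,1),(0,0),(1,0),\dots,(5,0)\}.\]

\begin{prop}\label{prop:family}
There are a finitely generated field $K$ of characteristic zero, a Galois extension $K'/K$ with group $S_\nu$, and a Heegner pair $(E,f)$ of type $(k,j)$ over $K$, such that:
\begin{enumerate}
\item $K'$ is purely transcendental over $\Q$;
\item $V(E)$ has the character of the permutation representation $\Pi$ of $S_\nu$ of degree $\nu$;
\item $V:=V(E_f)$ has dimension $m$, and for every $l$ its monodromy group contains $\SO(V)$.
\end{enumerate}
\end{prop}

We need a variant of a standard fact about groups containing reflections.

\begin{lem}\label{lem:group}
Let $G\subset\mathrm O(V)$ be an irreducible algebraic subgroup, over an algebraically closed field of characteristic zero. Suppose that $G$ contains a reflection and a nontrivial unipotent element, and that its elements $g$ with $\operatorname{rank}(g-1)\le2$ generate a dense subgroup. Then $G=\mathrm O(V)$.
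\end{lem}
\begin{proof}
Let $s\in G$ be the reflection in $v$. The irreducible $G^\circ$-submodules of $V$ span $V$ and have equal dimension. This dimension is at least $2$, because $G^\circ$ is not a torus. Choose such a submodule $V_1$ not orthogonal to $v$. It meets $v^\perp$, so $sV_1=V_1$ and $v\in V_1$. Thus $V_1$ is nondegenerate, and $\dim V_1\ge3$ because $\SO_2$ is abelian. Every $g\in G$ with $\operatorname{rank}(g-1)\le2$ then fixes a nonzero vector of $V_1$, and so preserves $V_1$. Hence $V_1=V$.

Decompose $\operatorname{Lie}G=\mf g^+\oplus\mf g^-$ under $s$. Then $\mf g^+v=0$ and $\mf g^-\subset v\wedge v^\perp$. It follows that $\langle v\rangle+\mf g^-v$ is stable under $\operatorname{Lie}G$, so it equals $V$. Therefore $\mf g^-=v\wedge v^\perp$, and this space generates $\mf{so}(V)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:family}]
\emph{The curve $E$ for $\nu=0$.} Let $K_0=\Q$ and take
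\[E:\ y^2+(1-t)xy-ty=x^3-tx^2,\qquad\Delta=t^5(t^2-11t-1).\]
It has four geometric bad fibres, all multiplicative, so $V(E)=0$. The fibres at $0$ and $\infty$ are $y^2\pm xy=x^3$, which are split.

\emph{The curve $E$ for $1\le\nu\le5$.} We use a construction of Mestre \cite{Me} and count points as in \cite{ALM}. Let $K_0=\Q(d_1,\dots,d_\nu)$ with indeterminates $d_i$, and put
\[D(x)=x^{6-\nu}(x^\nu+d_1x^{\nu-1}+\dots+d_\nu).\]
Write $D=h^2-g$ with $h$ a monic cubic and $\deg g\le2$. Then $g$ is a separable quadratic, since the specialization $D=x^6+2x^5$ gives $g=(5x^2-2x+1)/4$. Take
\[E:\ y^2=(t+h(x))^2-D(x)=2t\,h(x)+t^2+g(x).\]
The right side is a binary cubic in $x$ with distinct roots at $t=0$, so $E$ is smooth. In the coordinates $(2tx,2ty)$ the fibre at $t=0$ is $Y^2=X^3+g_2X^2$, where $g_2$ is the leading coefficient of $g$. So the reduction is multiplicative, and $E$ is not isotrivial. In the coordinates $(x/t,y/t^2)$ the fibre at $\infty$ is a cusp and the discriminant has valuation $4$, so the reduction there is additive.

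Consider a general specialization to a finite field $\Fq$. For fixed $x$, the sum over $t\in\Fq$ of the quadratic character of $(t+h(x))^2-D(x)$ is $q-1$ if $D(x)=0$ and $-1$ otherwise. For fixed $t$, the sum over $x$ is $O(q^{1/2})$, and at a good fibre it is minus the trace of Frobenius. Therefore
\[\tr(\Fr\mid V(E))=\#\{x\in\Fq:D(x)=0\}-1+O(q^{-1/2})=\tr(\Fr\mid\Pi)+O(q^{-1/2}).\]
This holds for all powers of $\Fr$, and the eigenvalues on both sides have absolute value one. So the error term vanishes, which proves (2). In particular $\deg\mf n=\nu+4$. As one fibre is additive, $E$ has at most $8$ geometric bad fibres.

\emph{The form $f$.} Let $f_0$ be a form of degree $j$ vanishing at $j$ of the points $0,\infty$. Let $Z$ be the reduced scheme of the remaining bad places, and let $P_i$ be the space of binary forms of degree $i$. We look for a $K_0$-rational variety of pairs
\[(f_1,z)\in P_{2k-j}\times H^0(Z,\mc O(k)),\qquad f_0f_1|_Z=z^2,\]
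that dominates $P_{2k-j}$.

If $\deg Z\le2k-j+1$, the map $f_1\mapsto f_0f_1|_Z$ is surjective. The variety of all pairs is then an affine bundle over the space of $z$, and it has the required property. This covers $\nu=0$.

Otherwise $j=0$ and $2k+1<\deg Z\le8\le3k+2$. Choose temporarily a coordinate $t$ with $\infty\notin Z$, and regard $P_k\subset P_{2k}$ as subspaces of $A=H^0(Z,\mc O)$. Write $z=z_0+z_1$ with $z_0\in P_k$ and $z_1$ in the span of the $t^i$ with $k<i<\deg Z$. The condition $z^2\in P_{2k}$ becomes
\[2z_0z_1+z_1^2=0\quad\text{in }A/P_{2k},\]
which is affine-linear in $z_0$. Multiplication by $z_1$ maps $P_k$ onto $A/P_{2k}$ for $z_1=t^{2k+1}$, hence for general $z_1$. Over this open set of $z_1$ the solutions form an affine bundle of total dimension $2k+1$. It dominates $P_{2k}$ because squaring has finite fibres.

Let $K$ be the function field of the variety just constructed, and let $f=f_0f_1$. Then $f_1$ is generic over $K_0$, and $(E,f)$ is a Heegner pair; the curve $Y$ has a rational point above $t=0$. Obtain $K'$ by adjoining the roots of $D$, with $K'=K$ if $\nu=0$. Then (1) holds, and $\dim V=m$ by Lemma \ref{lem:det}.

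\emph{Monodromy.} Write $f_1=c\prod(t-s_i)$, where $c$ and the $s_i$ are algebraically independent over $K_0$. Let $\Omega$ be an algebraic closure of $K_0(c,s_2,s_3,\dots)$, and let $\mc G$ be the twist of $V_lE$ by $f/(t-s_1)$, an irreducible sheaf on $\mathbb A^1_\Omega$. As a representation of $\Gamma_{\Omega(s_1)}$, the space $V$ is the middle convolution of $\mc G$ with the quadratic Kummer sheaf. By \cite[Chapters 2, 3 and 6]{Ka1} it is absolutely irreducible, and at a finite point with inertia group $I$ we have
\[V/V^I\cong(\mc G/\mc G^I)\otimes(\text{quadratic character of }I).\]
So the local monodromies at finite points, which generate a dense subgroup, satisfy $\operatorname{rank}(g-1)\le2$. At a finite multiplicative place in $Z$ we get a reflection, and at $s_2$ we get a nontrivial unipotent element. By Lemma \ref{lem:group} the monodromy group over $\Omega(s_1)$ is $\mathrm O(V)$. Passing to a finitely generated extension that contains $K$ does not change its identity component. This proves (3).
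\end{proof}

\section{Toric periods and point counts}\label{sec:period}

Let $(E,f)$ be a Heegner pair of type $(k,j)$, at first over $\Fq$. Put $F=\Fq(t)$ and $F'=\Fq(Y)$. Expanding the Euler product defines integers $a(D)$, indexed by effective divisors on $\PP^1$, with $L(E,T)=\sum a(D)T^{\deg D}$. Let $\pi_E$ be the cuspidal representation of $\mathrm{PGL}_2(\mathbb A_F)$ attached to $E$ \cite[\S9]{De}. For $\epsilon=\pm1$ put $\pi^\epsilon=\pi_E\otimes(-\epsilon)^{\deg\det}$, so that
\[L(1/2,\pi^\epsilon_{F'})=\det(1+\epsilon\Fr\mid U).\]

Let $\phi^\epsilon$ be the newform of $\pi^\epsilon$ whose first Fourier coefficient is $1$. It is a function on pairs $\mc E'\subset\mc E$ of rank two bundles on $\PP^1$ with $\mc E/\mc E'\cong\mc O_{\mf n}$. Suppose that $\mc E$ is an extension of $\mc O(n+2)$ by $\mc O$, with $n\geq0$ and $\mc O\subset\mc E'$. By Serre duality the extension class is a linear form $e$ on $H^0(\mc O(n))$. Let $H_e\subset\PP^n=\Sym^n\PP^1$ be its zero locus. With $\psi_0$ a nontrivial character of $\Fq$, the Fourier expansion reads
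\begin{equation}\label{eq:fourier}
\begin{split}
\phi^\epsilon(\mc E'\subset\mc E)&=(-\epsilon/q)^n\sum_{0\ne\omega\in H^0(\mc O(n))}\psi_0(e(\omega))\,a(\operatorname{div}\omega)\\
&=(-\epsilon/q)^n\Big(q\sum_{D\in H_e(\Fq)}a(D)-\sum_{D\in\PP^n(\Fq)}a(D)\Big).
\end{split}
\end{equation}

By the Heegner condition there is a divisor $\mf N\subset Y$ mapping isomorphically onto $\mf n$. A line bundle $L$ on $Y$ gives a pair $x_L=(\varphi_*L(-\mf N)\subset\varphi_*L)$. Fix $d\equiv k\bmod2$ so large that $\varphi_*L(-\mf N)$ is globally generated whenever $\deg L\ge d$, and so that $d\ge k+2$. Set
\[\Sigma_i=\sum_{L\in\Pic^{d+i}(Y)}\phi^+(x_L)\qquad(i=0,1).\]
These are rational numbers, by the Fourier expansion.

\begin{prop}\label{prop:wald}
With the convention $0^0=1$, we have
\[(\Sigma_0+\epsilon\Sigma_1)^2=(1+\epsilon)^j\,q^k\det(1+\epsilon\Fr\mid U).\]
\end{prop}
\begin{proof}
Write $\pi=\pi^\epsilon$. Let $\eta$ be the quadratic character of $F'/F$, and embed $T=F'^\times/F^\times$ in $\mathrm{PGL}_2$ by choosing an $F$-basis of $F'$. On a local Whittaker model put
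\[(W,W')=\int_{F_v^\times}W(\mathrm{diag}(a,1))\,\ov{W'(\mathrm{diag}(a,1))}\,d^\times a.\]
We use Waldspurger's formula over function fields \cite[Theorem 0.1]{CW}, with the Petersson norm evaluated by the Rankin--Selberg method (\cite[Proposition 2.1]{CST}; the unfolding is the same over $F$). It states that a form $\phi\in\pi$ with Whittaker function $\prod W_v$ satisfies
\begin{equation}\label{eq:wald}
\Big|\int_{T(F)\backslash T(\mathbb A_F)}\phi\,\Big|^2=L(1/2,\pi_{F'})\prod_v\beta_v,
\end{equation}
where
\[\beta_v=\frac{L_v(1,\eta)}{\zeta_v(1)L_v(1/2,\pi_{F'})}\int_{T(F_v)}(\pi_v(\tau)W_v,W_v)\,d\tau .\]
The measures are those of \cite[\S1.2]{CW}. They give volume $q$ to $\prod\mc O_v^\times$ and volume $q^{1-k}$ to $\prod\mc O_{F'_v}^\times/\mc O_v^\times$.

Take for $\phi$ the translate of $\phi^\epsilon$ by an element representing $x_{\mc O_Y}$. Then the period is $q^{1-k}$ times the sum of $\phi^\epsilon(x_L)$ over $\Pic(Y)/\varphi^*\Pic(\PP^1)$. That sum is $\Sigma_0+\epsilon\Sigma_1$. Let $\beta_v^0$ denote $\beta_v$ computed with unit groups of volume one. Then \eqref{eq:wald} becomes
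\[(\Sigma_0+\epsilon\Sigma_1)^2=q^kL(1/2,\pi_{F'})\prod_v\beta_v^0.\]

If $v$ splits, the torus is diagonal in a basis adapted to the pair of lattices. The integral is then $|\int W_v(\mathrm{diag}(a,1))d^\times a|^2=L_v(1/2,\pi)^2$ for the newvector $W_v$, so $\beta_v^0=1$.

If $v$ does not split and $\pi_v$ is unramified with parameters $\alpha^{\pm1}$, then
\[(W_v,W_v)=\frac{1+q_v^{-1}}{(1-q_v^{-1})(1-\alpha^2q_v^{-1})(1-\alpha^{-2}q_v^{-1})}.\]
For inert $v$ this is the value of the integral, so $\beta^0_v=1$. For ramified $v$ there is a second coset, represented by a uniformizer of $F'_v$. By Macdonald's formula the integral is $(W_v,W_v)$ times
\[1+\frac{q_v^{1/2}(\alpha+\alpha^{-1})}{q_v+1}=\frac{(1+\alpha q_v^{-1/2})(1+\alpha^{-1}q_v^{-1/2})}{1+q_v^{-1}},\]
and again $\beta^0_v=1$.

At each of the remaining $j$ places, $q_v=q$ and $\pi_v$ is the Steinberg representation twisted by the unramified character with value $-\epsilon$. A uniformizer of $F'_v$ acts on $W_v$ as the Atkin--Lehner involution, with eigenvalue $\epsilon$. We have $(W_v,W_v)=(1-q^{-2})^{-1}$ and $L_v(1/2,\pi_{F'})=(1+\epsilon q^{-1})^{-1}$. Hence $\beta_v^0=1+\epsilon$.
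\end{proof}

We return to the pair $(E,f)$ over the field $K$ of Proposition \ref{prop:family}.

\begin{prop}\label{prop:virtual}
There are smooth projective varieties $X_0^\pm,X_1^\pm$ over $K$ and an integer $w\geq0$ such that, for every $l$, the virtual characters
\[A_i(\sigma)=\sum_b(-1)^b\Big(\tr\big(\sigma\mid H^b(X^+_{i,\ov K},\Q_l(w))\big)-\tr\big(\sigma\mid H^b(X^-_{i,\ov K},\Q_l(w))\big)\Big)\]
satisfy
\begin{equation}\label{eq:square}
(A_0(\sigma)+\epsilon A_1(\sigma))^2=(1+\epsilon)^j\det(1+\epsilon\sigma\mid\Pi\oplus V)\qquad(\sigma\in\Gamma_K,\ \epsilon=\pm1).
\end{equation}
\end{prop}
\begin{proof}
Spread out $(E,f,\mf N)$ over a normal scheme $B$ of finite type over $\Z$ with function field $K$. We shrink $B$ freely, independently of $l$. In particular all fibres are Heegner pairs, and the elliptic surfaces of $E$ and $E_f$ are smooth and projective over $B$. We show that $\Sigma_i$, as a function on $B(\Fq)$, is given by counting points.

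Let $\mc S\to\PP^1$ be the minimal Weierstrass model of $E$. At a closed point $v$, good or bad, the Euler factor of $E$ is the zeta function of $\PP^1_v$ divided by that of the cubic $\mc S_v$. Multiply over all $v$ and expand the inverse as a geometric series. For $D$ of degree $n$ this gives
\begin{equation}\label{eq:aD}
a(D)=\sum_{s\geq0}(-1)^s\sum_{\substack{n_0+\dots+n_s=n\\ n_0\geq0,\ n_1,\dots,n_s\ge1}}\#Z_{n_0,\dots,n_s;D}(\Fq).
\end{equation}
Here $Z_{n_0,\dots,n_s;D}$ is the fibre over $D$ of the map
\[\Sym^{n_0}(\PP^1\times\PP^1)\times\Sym^{n_1}\mc S\times\dots\times\Sym^{n_s}\mc S\longrightarrow\Sym^n\PP^1\]
that projects zero-cycles to $\PP^1$ and adds them.

Next let $J=\Pic^{d+i}_{Y/K}$. It carries a Poincar\'e bundle because $Y(K)\ne\emptyset$. For $L\in J$, consider sections of $L(-\mf N)$ as sections of $\varphi_*L$. Vanishing at a given point of $\PP^1$ imposes two conditions if the point is outside $\mf n$, and one condition if it is in $\mf n$. So a general section vanishes nowhere. The residue fields of $J$ are infinite. By noetherian induction, $J$ is a finite union of locally closed strata, each carrying a family of such sections.

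Spread these data out over $B$. On each stratum, $x_L$ is presented as an extension to which \eqref{eq:fourier} applies, with $n=d+i-k-2$, and the loci $H_e$ form a closed subscheme of the product of the stratum with $\PP^n$. By \eqref{eq:fourier} and \eqref{eq:aD}, the function $q^{d-k-1}\Sigma_i$ is therefore an integral linear combination of the fibrewise point counts of finitely many $B$-schemes of finite type.

By resolution of singularities, the class of this combination in the Grothendieck group of $K$-varieties equals $[X_i^+]-[X_i^-]$ with $X_i^\pm$ smooth and projective. This relation spreads out as well. Put $w=d-k-1+k/2$, which is an integer because $k$ is even. Then $A_i(\Fr)=q^{-k/2}\Sigma_i$ at the closed points of $B[1/l]$. Now \eqref{eq:square} follows from Proposition \ref{prop:wald} and Chebotarev's theorem.
\end{proof}

\section{Lifting to the spin group}\label{sec:lift}

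If $(\nu,j)=(0,0)$, put $A=A_0+A_1$ and $a=1$. In the other cases the right side of \eqref{eq:square} vanishes for $\epsilon=-1$, so $A_0=A_1$. We then put $A=A_0$ and $a=2^{(\nu+j+\varepsilon)/2-1}$. Thus $a=1$ for $\nu\le2$, and $a=2,2,4$ for $\nu=3,4,5$. By \eqref{eq:spin} and \eqref{eq:square}, in all cases
\begin{equation}\label{eq:Achi}
A(\sigma)^2=a^2\chi(\tilde\sigma)^2\qquad(\sigma\in\Gamma_{K'}),
\end{equation}
where $\tilde\sigma\in\Spin(V)$ is either lift of the image of $\sigma$ in $\SO(V)$. The nonzero integer $A(1)$ is independent of $l$. After exchanging the $X_i^+$ with the $X_i^-$ if necessary, we assume it is positive.

\begin{prop}\label{prop:lift}
For every $l$, the representation $\Gamma_{K'}\to\SO(V)$ has a lift $\tilde r_l:\Gamma_{K'}\to\Spin_m(\bQl)$ with $A=a\cdot\chi\circ\tilde r_l$. If $8\mid m$, then $A_0$ and $A_1$ are the two half-spin characters of $\tilde r_l$.
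\end{prop}
\begin{proof}
Let $G$ be the monodromy group of $\Gamma_K$ on the semisimplified sum of $\Pi$, $V$ and the cohomology groups defining the $A_i$. Identify $\bQl$ with $\C$, and let $G_c$ be a maximal compact subgroup of $G(\C)$, with Haar measure of mass one. The identities \eqref{eq:square} hold on $G$. Their right sides are nonnegative on $G_c$, so the $A_i$ are real there. By Lemma \ref{lem:det} and Proposition \ref{prop:family}, $G$ maps onto
\[\{(\sigma,g)\in S_\nu\times\mathrm O(V):\operatorname{sgn}\sigma=\det g\}.\]

We first show that $A$ is a true character when $a>1$. The function $\det(1+g)$ has mean $2$ on the compact group $\SO(m)$ and vanishes on the other component of $\mathrm O(m)$. The sum of $\det(1+\sigma\mid\Pi)$ over the even permutations is $12$, $48$, $240$ for $\nu=3,4,5$, that is, $2\cdot\nu!$. Hence
\[\int_{G_c}A^2=\frac14\int_{G_c}\det(1+g\mid\Pi\oplus V)=1.\]
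Since $A(1)>0$, the virtual character $A$ is an irreducible character of $G$.

Let $G'\subset G$ be the Zariski closure of the image of $\Gamma_{K'}$, and put $\tilde G=G'\times_{\SO(V)}\Spin(V)$. Each component of $\tilde G$ is an irreducible variety that maps onto $\Spin(V)$. So \eqref{eq:Achi} gives $A=a\,\xi\chi$ for a class function $\xi:\pi_0(\tilde G)\to\{\pm1\}$ with $\xi(1)=1$. We claim that $\xi$ is a homomorphism.

Write $\xi=\sum n_\tau\tau$ in terms of the irreducible characters of $\pi_0(\tilde G)$. Then $\sum|n_\tau|^2=1$. The tensor products of the $\tau$ with the irreducible summands of $\spin$ are irreducible and pairwise distinct, so $an_\tau\in\Z$. If $a=1$, it follows that $\xi$ is a one-dimensional character. If $a>1$, then $an_\tau\ge0$ by the previous paragraph. So $a\xi$ is the character of an $a$-dimensional representation of a finite group in which every trace is $\pm a$. Such a representation is scalar, and the claim follows.

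On the nontrivial element of $\ker(\tilde G\to G')$ we have $\xi=-1$. Thus $(g,\tilde g)\mapsto\xi(g,\tilde g)\,\tilde g$ descends to a homomorphism $G'\to\Spin(V)$, which gives $\tilde r_l$.

Finally let $8\mid m$, so that $\nu=j=0$. By \eqref{eq:square} we have $\int_{G_c}(A_0^2+A_1^2)=2$ and $A_0A_1\ne0$. So each $A_i$ is irreducible up to sign. Their sum is $\chi\circ\tilde r_l$, so they are the half-spin characters.
\end{proof}

When $8\mid m$ we choose the identification of $\Spin(V)$ with $\Spin_m$ so that $A_0$ corresponds to the same half-spin representation for all $l$.

\section{Compatible systems over $\Q$}\label{sec:comps}

The next lemma adapts the use of Frobenius tori in \cite{LP}. Put $n=\lfloor m/2\rfloor\ge3$.

\begin{lem}\label{lem:density}
Let $\Gamma_\Q\to\SO(V_l)$ be representations on $m$-dimensional quadratic spaces over $\Q_l$, whose Frobenius polynomials are rational and independent of $l$. Suppose that every monodromy group $G_l$ is connected and semisimple of rank $n$. Suppose also that $G_l=\SO(V_l)$ and this group is split for all $l$ in a set $\mc P$ of $2^nn!$ primes. Then $G_l=\SO(V_l)$ for a density one set of $l$.
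\end{lem}
\begin{proof}
Over $\bQl$ we have $G_l=\prod\SO(V_{l,i})$ for an orthogonal decomposition of $V_l$ with no summand of dimension two and at most one of odd dimension.

Let $W_B=\{\pm1\}^n\rtimes S_n$, let $W_D$ be its subgroup of type $D_n$, and let $W\in\{W_B,W_D\}$ be the Weyl group of $\SO_m$. Let $F_p$ be the Frobenius polynomial at $p$, divided by $T-1$ if $m$ is odd. We consider only unramified $p$ for which $F_p$ is separable. Its splitting field $L_p$ has Galois group contained in $W_B$, and $W_D$ is the stabilizer of $\sqrt{\disc F_p}$. If $m$ is odd and $v\in V_l$ spans the fixed line of $\Fr_p$, then
\begin{equation}\label{eq:disc}
\disc F_p\equiv(-1)^n\det(v^\perp)\mod\Q_l^{\times2}.
\end{equation}

Since the $G_l$ are semisimple, $\Gamma_\Q$ has open image in any finite product of the groups $G_l(\Q_l)$. So, given maximal tori $T_l\subset G_l$ for finitely many $l$, there is a $p$ such that $\Fr_p$ is conjugate into each $T_l(\Q_l)$. Then $\Gamma_{\Q_l}$ acts on the roots of $F_p$ as on the nonzero weights of $T_l$. In a split group, every class of the Weyl group is the Frobenius class of an unramified torus. Using the primes of $\mc P$, we can thus make $\Gal(L_p/\Q)$ meet every $W_B$-class in $W$. By Jordan's lemma its intersection with $W_D$ then maps onto $S_n$. It also contains a double sign change, and a single one if $m$ is odd. So it contains $W$.

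We claim that for any Galois number field $L$ there is a $p$ with $\Gal(L_pL/L)\supset W$. We may assume that $L$ contains some $L_{p_0}$. Take $l'\notin\mc P\cup\{p_0\}$ split in $L$. Then $G_{l'}$ is split, so we can arrange in addition that Frobenius at $l'$ acts on $L_p$ as the reflection in a root of $D_n$. The group $\Gal(L_pL/L)$ is normal in $\Gal(L_p/\Q)$ and contains this reflection. Hence it contains $W_D$.

For odd $m$ we must also arrange that $\sqrt{\disc F_p}\notin L$. Suppose that $G_l$ fixed a line for almost all $l$. By \eqref{eq:disc}, the ratio of any two of the discriminants would be a square in almost all $\Q_l$, hence in $\Q$. This contradicts our freedom of choice at a prime of $\mc P$. So there is an odd prime $l''\notin\mc P\cup\{l'\}$, unramified in $L$, at which the odd-dimensional summand has dimension at least three. That summand is defined over $\Q_{l''}$ and represents elements of both even and odd valuation. Each of its anisotropic vectors is fixed by a maximal torus. By \eqref{eq:disc} we can make $\disc F_p$ have odd valuation at $l''$. This proves the claim.

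Choose $p_1,p_2,\dots$ inductively, taking for $L$ the compositum of the earlier fields. Let $C\subset W_B$ be stable under conjugation and meet every coset of $W$. The primes $l$ whose Frobenius avoids $C$ in each of $L_{p_1},\dots,L_{p_s}$ have density at most $(1-|W|^{-1})^s$. Hence, for $l$ in a set of density one, the Frobenius elements at $l$ in the fields $L_{p_i}$ include one above an $n$-cycle and one above an $(n-1)$-cycle. For odd $m$ they also include one inside and one outside $W_D$.

Fix such an $l$. The summands $V_{l,i}$ partition the $n$ pairs of roots of each $F_p$ into blocks, which Frobenius at $l$ permutes. The block of the odd-dimensional summand is stable, so the $n$-cycle shows that it is empty or everything. If it is empty, all blocks have size at least two, and the $(n-1)$-cycle shows that there is only one. So $G_l=\SO(V_l)$, unless $m$ is odd and $G_l$ fixes a line. In that case $\disc F_p$ is constant modulo $\Q_l^{\times2}$ by \eqref{eq:disc}, which the last two Frobenius elements exclude.
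\end{proof}

\begin{thm}\label{thm:six}
Let $m\ge6$ and let $\mc P_0$ be a finite set of primes. There are homomorphisms $r_l:\Gamma_\Q\to\Spin_m(\bQl)$, for all $l$, such that the $R_l=\spin\circ r_l$ are strictly compatible with coefficients in $\Q$. The image of $r_l$ is Zariski-dense for $l$ in a density one set containing $\mc P_0$. If $8\mid m$, both half-spin systems are strictly compatible.
\end{thm}
\begin{proof}
Let $B'$ be an open subset of an affine space over $\Q$ with function field $K'$, small enough that the $X_i^\pm$ and the elliptic surfaces extend to smooth projective families over it. Every $\tilde r_l$ factors through $\pi_1(B')$.

By comparison with Betti cohomology, the quadratic spaces $V$ for varying $l$ come from one space over $\Q$. So $\SO(V)$ is split for infinitely many $l$. Let $\mc P$ consist of $2^nn!$ such primes. By Hilbert irreducibility in the form of \cite[\S10.6]{SeMW}, there is a point $b\in B'(\Q)$ at which the fibre $V_b$ has monodromy group $\SO(V)$ for all $l\in\mc P\cup\mc P_0$.

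Let $S_l=\spin\circ\tilde r_{l,b}$. By Proposition \ref{prop:lift}, $a$ times the character of $S_l$ is a difference of Euler characteristics of fixed smooth projective varieties over $\Q$, twisted by $w$. So its Jordan--H\"older factors occur in their cohomology, and its Hodge--Tate weights are independent of $l$. By (S), its traces on each Weil group at $p\neq l$ are rational and independent of $l$.

By (RZ), $V_b$ is pure of weight $0$ at every $p\ne l$. The same then holds for $S_l\otimes S_l$, which is a summand of $\bigwedge^*V_b$, and hence for $S_l$. So Lemma \ref{lem:strict} applies to $S_l$, and likewise to its half-spin summands when $8\mid m$.

Let $r_l$ be the projection of $\tilde r_{l,b}$ to a Levi factor of a parabolic subgroup minimal among those containing its image. Then $\spin\circ r_l$ is the semisimplification of $S_l$. In the same way, the semisimplification of $V_b$ is valued in $\SO(V)$ over $\Q_l$. Let $G_l$ be its monodromy group. The rank and the component group of $G_l$ are independent of $l$ \cite[6.12 and 6.14]{LP}, so $G_l$ is connected of rank $n$. A character of $G_l$ gives a de Rham character of $\Gamma_\Q$ of weight $0$, which has finite order. So $G_l$ is semisimple. Lemma \ref{lem:density} now completes the proof, since no proper closed subgroup of $\Spin_m$ maps onto $\SO_m$.
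\end{proof}

\section{The group $\Spin_5$}\label{sec:five}

Here $\Spin_5=\Sp_4$, and $\spin$ is the standard representation. We construct an orthogonal sheaf of rank four on $\PP^1_\Q$ whose $H^1$ has dimension four. It is the tensor product of two projective representations with the same cocycle.

Let $F=\Q(x)$ and $M=\Q(\zeta_8)$, and put
\[P=x^2+6x+25,\qquad Q=x^2-4x+\tfrac{20}3,\qquad C=x^2+5x+\tfrac{50}3.\]
One checks that
\begin{equation}\label{eq:ids}
C^2Q-x^4P=\tfrac{50000}{27},\qquad16P-10(x+6)^2=6Q,\qquad Q=(x-2)^2+6\left(\tfrac23\right)^2.
\end{equation}
The polynomial $x^4P$ is a known Belyi polynomial; see \cite{Mu}. We write $\chi_u$ for the character of $F(\sqrt u)/F$, and $(u,v)$ for the cup product in $H^2(\Gamma_F,\{\pm1\})$, written additively.

\emph{The first factor.} Let $s^2=C^2Q/(x^4P)$, so that $F(s)=F(\sqrt{PQ})$. Consider
\[E_s:\ y^2=X^3+4X^2+2(1+s)X,\qquad\Delta=2^9(1+s)^2(1-s).\]
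With $\delta=\sqrt{-2}$, the formula
\[\mu_s(X,y)=\Big(\frac{y^2}{\delta^2X^2},\ \frac{y(2+2s-X^2)}{\delta^3X^2}\Big)\]
defines a $2$-isogeny $E_s\to E_{-s}$, and $\mu_{-s}\mu_s=-2$. As in Ribet's theory of $\Q$-curves \cite{Ri}, let $g\in\Gamma_F$ act on $V_lE_s\otimes\ov M_\lambda$ by
\[\rho(g)=g\quad\text{if }g(s)=s,\qquad\rho(g)=2^{-1/2}\mu_{-s}\circ g\quad\text{if }g(s)=-s.\]
Then $\det\rho$ is the cyclotomic character. Write $g(s)=(-1)^{e(g)}s$ and $g(\delta)=(-1)^{e'(g)}\delta$. Direct computation gives
\[\rho(g)\rho(h)=c(g,h)\rho(gh),\qquad c(g,h)=(-1)^{(e(g)+e'(g))e(h)}.\]
The class of $c$ is $(-2PQ,PQ)=(2,PQ)$.

\emph{The second factor.} Let $\theta=15\big(4P+(x+6)\sqrt{10P}\big)$. By \eqref{eq:ids} its norm to $F$ is $15^2\cdot6PQ$. Let $\tau$ be the real representation of $\Gamma_F$ induced from the character of $F(\sqrt\theta)/F(\sqrt{10P})$. Its image is dihedral of order $8$, and $\det\tau=\chi_{15Q}$. Inertia acts through a rotation of order four at the zeros of $P$, through a reflection at the zeros of $Q$, and trivially elsewhere on $\PP^1$.

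The trace form of $F(\sqrt\theta)/F$ is $\langle1,10P,15P,PQ\rangle$, and the permutation representation is $1\oplus\chi_{10P}\oplus\tau$. By Serre's formula \cite{Se84}, the Hasse--Witt invariant of the former is the Stiefel--Whitney class $w_2$ of the latter plus $(2,6PQ)$. Hence
\[w_2(\tau)=(15P,-15Q)+(2,6PQ).\]
The norm of $\theta$ shows that $(10P,-15Q)=0$. Therefore
\begin{align*}
w_2(\tau\oplus\det\tau)&=(6,-15Q)+(2,6PQ)+(15Q,-1)\\
&=(2,PQ)+(-6,Q)+(6,-15)+(3,-2)=(2,PQ).
\end{align*}
The last step uses \eqref{eq:ids}, $-15=3^2-6\cdot2^2$ and $3-2=1$.

This class is the obstruction to lifting $\tau\oplus\det\tau$ from $\SO_3$ to $\mathrm{SL}_2$. So there is a continuous map $W$ from $\Gamma_F$ to the binary dihedral group of order $16$ in $\mathrm{SL}_2(M)$ that lifts $\tau\oplus\det\tau$ and satisfies $W(g)W(h)=c(g,h)W(gh)$. Then
\[\mc F=\rho\otimes W\]
is a representation of $\Gamma_F$ with a symmetric pairing valued in $\ov M_\lambda(1)$. We are free to multiply $W$ by a quadratic character.

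\begin{lem}\label{lem:local}
One can choose $W$, independently of $\lambda$, so that the local monodromy of $\mc F$ has eigenvalues $(1,1,i,-i)$ at the zeros of $P$, eigenvalues $(1,1,-1,-1)$ at the zeros of $Q$, and all eigenvalues $-1$ at $\infty$, and is trivial elsewhere.
\end{lem}
\begin{proof}
Let $g$ generate inertia at a zero of $PQ$. Then $\rho(g)^2=-\rho(g^2)$, and $g^2$ generates inertia for $F(s)$. Above a zero of $P$ the function $s$ has a simple pole, so $E_s$ has type $\mathrm{III}^*$ and $\rho(g)$ has order $8$. Above a zero of $Q$ the reduction is good, so $\rho(g)$ has order $4$. In both cases $W(g)$ has the same order as $\rho(g)$, and both have determinant one. This gives the stated eigenvalues, up to sign at $P$.

By \eqref{eq:ids}, $s^2\ne1$ at finite points. So at the other finite points $E_s$ has good reduction, except above $x=0$, where it has type $\mathrm I_0^*$. Thus inertia acts on $\mc F$ by $\pm1$ at those points. All these signs can be read off from Betti homology, so they do not depend on $\lambda$. We correct them by twisting $W$ by $\chi_u$ for a suitable $u\in\Q[x]$.

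It remains to find the sign at $\infty$, where $E_s$ is multiplicative. On $\Gamma_{F(s)}$ the map $W$ is a homomorphism. Since $P$ and $Q$ are positive definite, the real curve $y^2=PQ$ has two ovals, each mapping bijectively to $\PP^1(\mathbb R)$. Fix one of them. Both conjugates of $\theta$ are positive for real $x$, so $W$ sends the complex conjugations along the oval to $\pm1$. The product of the complex conjugations on the two sides of a point generates inertia there. So the sign changes exactly at the points where $W$ ramifies, and their number on the oval is even. The only finite one lies above $x=0$. Hence $W$ has monodromy $-1$ above $\infty$.
\end{proof}

Put $S_\lambda=H^1(\PP^1_{\bQ},\iota_*\mc F)$. By Lemma \ref{lem:local} and the Euler characteristic formula, its dimension is $4\cdot2+4-8=4$. Cup product gives a perfect $\Gamma_\Q$-invariant alternating form on it.

\begin{lem}\label{lem:fivecomp}
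The $S_\lambda$ satisfy the hypotheses of Lemma \ref{lem:strict}. Their Hodge--Tate weights are $\{1,1,-1,-1\}$ or $\{0,0,0,0\}$.
\end{lem}
\begin{proof}
Choose a finite Galois extension $F_1/F$ that contains $s$ and $\delta$ and through which $W$ factors. Let $Z/\Q$ be the elliptic surface of $E_s$ over the curve $C_1$ with function field $F_1$. Then $S_\lambda$ is the space of $\Gal(F_1/F)$-invariants in $H^1(C_{1,\bQ},\iota_*V_lE_s)\otimes\ov M_\lambda^{\,2}$. The group acts through rational self-maps of $Z$ and matrices over $M$. So $S_\lambda$ is cut out of $H^2(Z\sqcup Z)(1)$ by an algebraic projector with coefficients in $M$. Now (S) and (RZ) give the conditions at $p\ne l$.

For each embedding $M\to\C$, the Betti realization has Hodge types among $(1,-1)$, $(0,0)$, $(-1,1)$. The involution induced by complex conjugation on $Z(\C)$ preserves the alternating form and exchanges $H^{1,-1}$ with $H^{-1,1}$. If these were lines, it would act with determinant $-1$ on the symplectic plane they span. So they have dimension $0$ or $2$.

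This dimension does not depend on the embedding. Indeed, an automorphism of $M$ that fixes $\sqrt2$ preserves the isomorphism class of $\mc F$. One that negates $\sqrt2$ twists $\rho$ by $\chi_{PQ}$ and, by comparison of traces, twists $W$ by $\chi_{6PQ}$. So it twists $\mc F$ by the constant character $\chi_6$. The Hodge--Tate comparison theorem completes the proof.
\end{proof}

The monodromy group will be determined by the behaviour at $5$.

\begin{lem}\label{lem:at5}
Let $\lambda\nmid5$. Over a sufficiently large finite extension of $\Q_5$, with residue field of order $q=5^e$, the Frobenius eigenvalues on $S_\lambda$ are $\alpha,\bar\alpha,\alpha/q,\bar\alpha/q$, where $\alpha=(2+i)^e$.
\end{lem}
\begin{proof}
We use the smooth model of $\PP^1$ with coordinate $x$. Since $P\equiv Q\equiv x(x+1)\bmod5$, the complement of $\infty$ and of $PQ=0$ has special fibre $U_0=\PP^1-\{0,-1,\infty\}$.

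By \eqref{eq:ids}, $s^2\equiv1$ at the generic point of the special fibre. So its decomposition group fixes $s$, and $E_s$ has multiplicative reduction there. The image of $W$ is a $2$-group, so $W$ is unramified there after enlarging the base. By Abhyankar's lemma, the nearby cycles of $\mc F$ on $U_0$ form a lisse sheaf $\Psi$, whose local monodromy at $\infty$ is that of $\mc F$. The sheaf $\Psi$ is an extension of $W_0$ by $W_0(1)$, where $W_0$ is a quadratic twist of the reduction of $W$.

By Lemma \ref{lem:local}, $W_0$ has monodromy $-1$ at $\infty$. Its monodromy at $0$ lies above a reflection in the image of $\tau$, because $Q$ has a simple zero there modulo $5$. So that monodromy has order four. It follows that, after enlarging $\Fq$, the sheaf $W_0$ is the sum of the two Kummer sheaves of order four attached to $y^4=x(x+1)$. This curve has genus one and complex multiplication by $\Z[i]$. So $H^1_c(U_0,W_0)$ has eigenvalues $\alpha,\bar\alpha$ for suitable $q$, and $H^1_c(U_0,\Psi)$ has the four stated eigenvalues.

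The sheaf $\Psi$ has no inertia invariants at the three punctures. Hence $H^1_c(U_0,\Psi)\to H^1(U_0,\Psi)$ is an isomorphism. By proper base change this map factors through $S_\lambda$, which has the same dimension.
\end{proof}

\begin{thm}\label{thm:five}
The semisimplifications $R_\lambda$ of the $S_\lambda$ form a strictly compatible system valued in $\Sp_4$. The monodromy group is $\Sp_4$ for all $\lambda\nmid5$.
\end{thm}
\begin{proof}
The first assertion follows from Lemmas \ref{lem:strict} and \ref{lem:fivecomp}. Let $\lambda\nmid5$, and let $L$ be a Galois number field over which the monodromy group of $S_\lambda$ is connected. Suppose that $S'$ is a proper nonzero $\Gamma_L$-subrepresentation.

By purity at $5$, the monodromy operator maps the eigenlines for $\alpha,\bar\alpha$ onto those for $\alpha/q,\bar\alpha/q$. The character $\det S'$ comes from an algebraic Hecke character of weight $0$. So the product of the eigenvalues on $S'$ has absolute value one. These eigenvalues are therefore $\{\alpha,\alpha/q\}$ or $\{\bar\alpha,\bar\alpha/q\}$. Thus every such $S'$ has dimension two, and $\det S'$ takes the value $(\alpha/\bar\alpha)^{\pm1}$, which has infinite order.

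In particular $S'$ is isotropic, and $S_\lambda/S'\cong S'^\vee$ is not isomorphic to $S'$. So there are at most two such subrepresentations, and $S'$ is stable under $\Gamma_{L_0}$ for a field $L_0$ of degree at most two. The character $\det S'$ of $\Gamma_{L_0}$ has weight $0$ and infinite order. By Lemma \ref{lem:fivecomp} its Hodge--Tate weights lie in $\{0,\pm2\}$. Hence $L_0$ is imaginary quadratic and the infinity type is $(2,-2)$. For a $5$-adic valuation $v$, the value of this character on our Frobenius element then has valuation $0$ or $\pm2v(q)$. But $v(\alpha/\bar\alpha)=\pm v(q)$, a contradiction.

So the identity component of the monodromy group acts irreducibly. It has rank two because $\alpha$ and $\bar\alpha$ are multiplicatively independent. It is therefore $\Sp_4$.
\end{proof}

\section{Realization in the cohomology of one variety}\label{sec:coh}

In both constructions there are a smooth projective variety $Z/\Q$ and an integer $w\geq0$ such that the irreducible summands of every $R_\lambda$ are Jordan--H\"older factors of $H^*(Z_{\bQ},\bQl(w))$. They have weight $0$, so they occur in degree $2w$. This cohomology is not known to be semisimple. The following statement nevertheless completes the proof of Theorem \ref{main}.

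\begin{prop}\label{prop:coh}
Given $Z$, $w$ and $N$, there are a geometrically connected smooth projective variety $X/\Q$ and an integer $i$ with the following property. For every $l$, each semisimple representation of dimension at most $N$ whose summands are Jordan--H\"older factors of $H^{2w}(Z_{\bQ},\bQl(w))$ embeds in $H^{2i}(X_{\bQ},\bQl(i))$.
\end{prop}
\begin{proof}
After replacing $Z$ by $Z\sqcup\PP^w$, we may assume that $H=H^{2w}(Z_{\bQ},\bQl(w))$ contains the trivial representation. Let $h=\dim H$. Let $R=H_2/H_1$ be an irreducible subquotient, and put $d=\dim H_1<h$ and $\psi=\det H_1$. Exterior multiplication gives embeddings
\[\psi\hookrightarrow H^{\otimes d},\qquad R\otimes\psi\hookrightarrow\textstyle\bigwedge^{d+1}H\subset H^{\otimes(d+1)}.\]
The character $\psi$ is de Rham of weight $0$, so it has finite order. Its value at a Frobenius element lies in the splitting field of a rational polynomial of degree $h$. So $\psi^e=1$ for an integer $e\geq1$ depending only on $h$. Hence $R$ embeds in $H^{\otimes(ed+1)}$, and so in $H^{\otimes eh}$.

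By the K\"unneth formula, the disjoint union of $N$ copies of $Z^{eh}$ has the required property, with $i=weh$. To obtain a connected variety, embed this union in a projective space with codimension at least two, blow it up, and increase $i$ by one.
\end{proof}

\section{Comparison with the work of Tang}\label{sec:comp}

The constraint imposed by the real place is discussed in \cite[\S1]{Ta}. The following form of it accounts for the shape of Theorem \ref{main}.

\begin{lem}\label{lem:real}
Let $\mu$ be a cocharacter of $\Spin_m$ over $\C$, and let $c\in\Spin_m(\C)$ satisfy $c^2=1$ and $c\mu c^{-1}=\mu^{-1}$. If $m\equiv3,4,5\bmod8$, the fixed space of $\mu$ in the standard representation $V$ has dimension at least $3,4,3$ respectively.
\end{lem}
\begin{proof}
An involution in $\SO_m$ lifts to an involution only if its $(-1)$-eigenspace has dimension divisible by four. So $\tr(c\mid V)\equiv m\bmod8$. Since $c$ exchanges opposite weight spaces, $|\tr(c\mid V)|\le\dim V^\mu$.
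\end{proof}

Assume the Hodge and Tate conjectures for this paragraph. A representation satisfying (2) and (3) of Theorem \ref{main} is then the realization of a motive over $\Q$ with group $\Spin_m$. The lemma applies to its Hodge cocharacter and complex conjugation, for every embedding of the coefficients. For $m=3,4$ the Hodge structure is trivial, so the motive is an Artin motive, which is absurd. For $m\equiv3,4,5\bmod8$ the cocharacter commutes with a copy of $\Spin_3$, so no spin or half-spin representation has distinct Hodge--Tate weights. For $m=5$ all weights of $\mu$ on the Lie algebra are even. Griffiths transversality then prevents the Hodge structure from varying, which is why \S\ref{sec:five} uses an isolated example.

For $m\equiv0,1,7\bmod8$, Tang's systems have distinct Hodge--Tate weights and are potentially automorphic. Ours have rational coefficients, factor through $\Spin_m$ at every prime, and have full monodromy at any prescribed finite set of primes. For the other five residue classes we know of no earlier examples over $\Q$. We have not shown that our systems are potentially automorphic. For $m\equiv2,4,6\bmod8$ we have proved compatibility only for the sum of the two half-spin representations.

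Finally, part (2) of Theorem \ref{main}, like Tang's theorem, is stated for a density one set of primes. Lee \cite[\S1]{Lee} reports a theorem announced by OpenAI, according to which the identity component of the monodromy group is independent of $\lambda$ in a pure compatible system that is integral up to twist. Our systems satisfy these hypotheses, so that theorem would give Zariski-dense image for every $\lambda$. We have not used it.

\end{document}
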